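\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Laws, disjoint paths and lacunary hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a relative isoperimetric inequality for groups satisfying a non-trivial law. If two sets of $N$ elements lie in a set of diameter $n$, then the paths of length $O(n)$ joining them cannot be blocked by fewer than about $(N/n)^c$ vertices, where $c>0$ depends only on the length of the law. We deduce that a subgroup of exponential growth in a lacunary hyperbolic group satisfies no law, which solves a problem of Ol'shanskii, Osin and Sapir. In fact, a group of exponential growth with a law admits no coarse embedding, and no regular map, into a lacunary hyperbolic group. We also show that the asymptotic cones of such a group are not disconnected by any closed separable subset, and that every finitely generated group with a law is either virtually nilpotent or has separation profile bounded below by a power.
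\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Laws and subgroups of lacunary hyperbolic groups}

A finitely generated group is \emph{lacunary hyperbolic} if at least one of its asymptotic cones is an $\mathbb R$-tree. Ol'shanskii, Osin and Sapir \cite{OOS} introduced these groups and described them as the direct limits of $\delta_i$-hyperbolic groups in which the injectivity radii $r_i$ satisfy $\delta_i=o(r_i)$. Their examples include infinite torsion groups, Tarski monsters and elementary amenable groups of exponential growth. Thus the Tits alternative fails in this class. The following problem asks whether a weak form of it survives.

\begin{prob}[{\cite[Problem 7.2]{OOS}}]\label{OOSprob}
Is there a lacunary hyperbolic group with a finitely generated subgroup that has exponential growth and satisfies a non-trivial law?
\end{prob}

The following partial results were known.

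\begin{itemize}
\item There is no such subgroup if the law is $x^n=1$ \cite[Theorem 3.18(c)]{OOS}, or if $r_i\ge\exp\exp(C\delta_i)$ for a large constant $C$ \cite[Remark 7.3]{OOS}.

\item There is no such undistorted subgroup. Indeed, an undistorted subgroup is itself lacunary hyperbolic, while by a theorem of Dru\c tu and Sapir \cite{DS} the asymptotic cones of a group with a law have no cut points unless the group is virtually cyclic.

\item Hume and Sisto \cite{HS} proved that a group of exponential growth and linear divergence does not coarsely embed in a \emph{hyperbolic} group. By \cite{DS}, this applies to groups with a law. Their argument compares the hyperbolicity constant with the compression function of the embedding. No such comparison is available when $\delta_i\to\infty$ and $r_i/\delta_i$ grows slowly.

\item Erschler and Zheng \cite{EZ} constructed particular elementary amenable lacunary hyperbolic groups in which no finitely generated subgroup, apart from the virtually cyclic ones, is quasi-isometric to a group with a law.
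\end{itemize}

We answer Problem \ref{OOSprob} negatively, with no assumption on the law, on the distortion, or on the ratio $r_i/\delta_i$. The subgroup need not be finitely generated.

\begin{theorem}[Corollary \ref{subgroups}]\label{I1}
Let $L$ be a lacunary hyperbolic group.
\begin{enumerate}
\item[(a)] A subgroup that has exponential growth in $L$ satisfies no non-trivial law.
\item[(b)] If a finitely generated subgroup of $L$ is quasi-isometric to a group satisfying a non-trivial law, then it is virtually cyclic or has intermediate growth.
\end{enumerate}
\end{theorem}

The obstruction turns out to be geometric. A map between graphs of bounded degree is \emph{regular} \cite{BST} if it is Lipschitz and its fibers have bounded size. Inclusions of finitely generated subgroups and coarse embeddings are regular.

\begin{theorem}[Theorems \ref{lacunary} and \ref{hypnil}]\label{I2}
Let $G$ be a finitely generated group satisfying a non-trivial law.
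\begin{enumerate}
\item[(a)] If $G$ admits a regular map to $L\times P$, where $L$ is lacunary hyperbolic and $P$ is a finitely generated group of subexponential growth, then $G$ has subexponential growth.
\item[(b)] If $G$ admits a regular map to the product of a hyperbolic graph of bounded degree and a finitely generated nilpotent group, then $G$ is virtually nilpotent.
\end{enumerate}
\end{theorem}

Part (b) is the counterpart, for groups with a law, of a theorem of Tessera \cite{T} on regular maps from amenable groups to hyperbolic groups. Neither part allows a second hyperbolic factor, since the lamplighter group is metabelian and embeds quasi-isometrically in a product of two trees.

\subsection{An isoperimetric inequality for groups with a law}

Everything in this paper follows from one statement. The theorem of Dru\c tu and Sapir provides a short path avoiding one given ball. We provide short paths avoiding an arbitrary set of controlled cardinality.

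\begin{theorem}[Corollary \ref{cut}]\label{I3}
Let $G$ be a finitely generated group and $H$ a subgroup satisfying a law of length $m$. Let $A,B\subseteq H$ be finite sets, each with at least $N$ elements, such that $\dist(a,b)\le n$ for all $a\in A$, $b\in B$. If $Z\subseteq G$ meets every path of length at most $4mn$ from $A$ to $B$ in the Cayley graph of $G$, then
$$|Z|\ \ge\ \frac1{4m}\left(\frac N{n+1}\right)^{1/2m}.$$
\end{theorem}

The sets $A$ and $B$ are arbitrary, and the constants depend neither on the group nor on its generators. In this uniform form the inequality characterizes the groups that satisfy a law (Proposition \ref{converse}).

To prove it, we substitute random elements of $A^{-1}B$ into the law. This gives a random loop, one side of which joins $A$ to $B$. Either the rest of the loop is well spread out, or part of it passes through some vertex with high probability, and then that vertex supplies a shortcut. Following the trajectory of a law one letter at a time is an idea that also appears in Ab\'ert's work on permutation groups \cite{A}.

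\subsection{Cut sets in asymptotic cones and in Cayley graphs}

It is shown in \cite[Section 5]{OOS} that an asymptotic cone without cut points may still be disconnected by a finite set. In the presence of a law and exponential growth, much larger sets fail to disconnect it.

\begin{theorem}[Theorem \ref{cones}]\label{I4}
If a finitely generated group of exponential growth satisfies a non-trivial law, then each of its asymptotic cones remains path connected after any closed separable subset is removed.
\end{theorem}

Similarly, such a group is not coarsely separated by a set of subexponential growth (Theorem \ref{coarse}). Bensaid, Genevois and Tessera \cite{BGT} established statements of this kind for wreath products and for certain Lie groups.

The last application concerns the separation profile $\sep_G$ of Benjamini, Schramm and Tim\'ar \cite{BST}. It is known for nilpotent groups \cite{HMT}, and Le Coz and Gournay \cite{LG} gave strong lower bounds for solvable groups. Our bound is weaker in those cases, but it holds for every law. For example, it applies to all infinite finitely generated groups of bounded exponent.

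\begin{theorem}[Theorem \ref{separation}]\label{I5}
If a finitely generated group $G$ satisfies a law of length $m$ and is not virtually nilpotent, then $\sep_G(n)\ge n^{1/(54m^2)}$ for all sufficiently large $n$.
\end{theorem}

These results are narrower in scope than \cite{OOS}, and they stop short of a full alternative: we do not remove the case of intermediate growth from Theorem \ref{I1}(b). It is not known whether any group of intermediate growth satisfies a law (see \cite{EZ}).

\subsection{Plan of the paper}

Section \ref{prel} fixes the notation and contains two lemmas on hyperbolic graphs. Theorem \ref{I3} and its converse are proved in Section \ref{paths}. In Section \ref{maps} we bound the growth of a group with a law at any scale where it maps to a hyperbolic graph, and deduce Theorems \ref{I1} and \ref{I2}. Section \ref{cuts} deals with cut sets, and Section \ref{open} lists some problems.

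\section{Preliminaries}\label{prel}

\subsection{Cayley graphs, growth and laws}

Let $G$ be a group with a finite generating set $S$. We write $\Gamma(G)$ for its Cayley graph, with edges joining $g$ to $gs$, and $\dist$ for the word metric. Balls are closed sets of vertices, and $\Ball_G(n)$ is centered at $1$. We use the same letter for a word in $S^{\pm1}$ and for the element it represents. For a subgroup $H\le G$, put
$$f_{H,G}(n)=|H\cap\Ball_G(n)|,\qquad \gamma_G(n)=f_{G,G}(n).$$
The subgroup $H$ has \emph{exponential growth in $G$} if $f_{H,G}(n)\ge e^{hn}$ for some $h>0$ and all large $n$.

The function $\gamma_G$ is submultiplicative. Hence $h=\lim\frac1n\log\gamma_G(n)$ exists, and $\gamma_G(n)\ge e^{hn}$ for every $n$. If $G$ is not virtually nilpotent, then
\begin{equation}\label{superpoly}
\log\gamma_G(n)/\log n\to\infty
\end{equation}
by Gromov's theorem \cite{Gr} in the form given by van den Dries and Wilkie \cite{DW}.

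In a graph whose degrees are at most $D$, where $D\ge2$, a ball of radius $t$ has at most $D^{t+1}$ vertices. A map between the vertex sets of two graphs is \emph{$\kappa$-regular} if adjacent vertices go to vertices at distance at most $\kappa$ and each fiber has at most $\kappa$ elements. We always take $\kappa$ to be a positive integer. Products of graphs carry the sum of the two metrics.

A \emph{law of length $m$} is an identity $w(x,y)=1$, where $w$ is a cyclically reduced word of length $m\ge1$ in two letters. Every free group of finite rank embeds in $F_2$, so any non-trivial law implies one of this form.

\subsection{Hyperbolic graphs}

A connected graph is \emph{$\delta$-hyperbolic} if in every geodesic triangle each point of a side is within distance $\delta$ of one of the two other sides. Throughout the paper $\delta$ is a positive integer. The first lemma is standard.

\begin{lemma}\label{near}
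Let $y_0,\dots,y_\ell$ be vertices of a $\delta$-hyperbolic graph with $\dist(y_{j-1},y_j)\le\kappa$ for all $j$. If $\ell\le2^k\delta$ for an integer $k\ge0$, then every point of a geodesic from $y_0$ to $y_\ell$ is within distance $(k+\kappa)\delta$ of some $y_j$.
\end{lemma}

\begin{proof}
If $k=0$, the geodesic has length at most $\kappa\delta$. If $k>0$, let $j=\min(\ell,2^{k-1}\delta)$. Our point is within distance $\delta$ of a geodesic $[y_0,y_j]$ or $[y_j,y_\ell]$, and induction applies to both.
\end{proof}

The second lemma says that every large finite set in a hyperbolic graph has a bottleneck.

\begin{lemma}\label{bottleneck}
Let $Y$ be a $\delta$-hyperbolic graph with degrees at most $D$, where $D\ge2$, and put $V=D^{2\delta+2}$. Let $\varphi$ be a map from a finite set $U$ to the vertices of $Y$ whose fibers have at most $F$ elements, where $F\ge1$. Suppose that $|U|\ge4VF$. Then there are a vertex $p$ and subsets $A,B\subseteq U$, each with at least $|U|/(4V)$ elements, such that every geodesic from $\varphi(A)$ to $\varphi(B)$ passes within distance $\delta$ of $p$.
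\end{lemma}

\begin{proof}
Fix a vertex $o$ and a spanning tree of $Y$ in which the paths starting at $o$ are geodesics of $Y$. The \emph{depth} of a vertex is its distance from $o$. For $u\in U$, let $\tau_u$ be the path in the tree from $o$ to $\varphi(u)$. For a vertex $y$, let $U_y=\{u\in U\mid y\in\tau_u\}$.

Put $\lambda=|U|/(4V)$. Since $U_o=U$, there is a vertex $p$ of maximal depth with $|U_p|\ge\lambda$. Denote its depth by $t$, and set
$$A=U_p,\qquad B=\{u\in U\mid \dist(p,\tau_u)>\delta\}.$$

Suppose that $u\notin B$. Then $\tau_u$ has a vertex $y$ with $\dist(y,p)\le\delta$, and the depth of $y$ differs from $t$ by at most $\delta$. If $\varphi(u)$ has depth at most $t$, then $\varphi(u)\in\Ball(p,2\delta)$. This accounts for at most $VF$ elements $u$. Otherwise $\tau_u$ has a vertex $y'$ of depth $t+1$. In this case $y'\in\Ball(p,2\delta+1)$, and $|U_{y'}|<\lambda$ by the choice of $p$. This accounts for at most $V\lambda$ elements. Therefore
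$$|B|\ge|U|-VF-V\lambda\ge|U|/2\ge\lambda.$$

Finally, let $a\in A$ and $b\in B$. Consider the triangle formed by $\tau_a$, $\tau_b$ and any geodesic from $\varphi(a)$ to $\varphi(b)$. The vertex $p$ lies on $\tau_a$ and is farther than $\delta$ from $\tau_b$. So it is within distance $\delta$ of the third side.
\end{proof}

\subsection{Asymptotic cones and lacunary hyperbolic groups}

Let $\omega$ be a non-principal ultrafilter and let $d=(d_j)$ be positive numbers tending to infinity. The points of $\Con^\omega(G,d)$ are represented by sequences $(x_j)$ in $G$ with $\dist(1,x_j)=O(d_j)$. The distance is $\lim^\omega\dist(x_j,y_j)/d_j$, and sequences at distance zero are identified. This is a geodesic space. Paths of length $O(d_j)$ in $\Gamma(G)$ starting in $\Ball_G(O(d_j))$, parametrized with constant speed, converge to a Lipschitz path in the cone.

We use the following description of lacunary hyperbolic groups.

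\begin{theorem}[{\cite[Theorem 3.3 and Remark 3.4]{OOS}}]\label{limit}
Let $L$ be lacunary hyperbolic. Then there are groups $L_i$, all generated by images of one finite set $S$, and epimorphisms $L_i\to L$ compatible with $S$, such that $\Gamma(L_i)$ is $\delta_i$-hyperbolic, the map $L_i\to L$ is injective on $\Ball_{L_i}(r_i)$, $r_i\to\infty$, and $\delta_i/r_i\to0$.
\end{theorem}

\section{Paths in groups satisfying a law}\label{paths}

\subsection{A random path with small congestion}

\begin{theorem}\label{flow}
Let $G$ be a finitely generated group and $H\le G$ a subgroup satisfying a law of length $m$. Let $N>0$ and $n\ge1$, and let $A,B\subseteq H$ be finite sets such that $|A|,|B|\ge N$ and $\dist(a,b)\le n$ for all $a\in A$, $b\in B$. Then there is a random path in $\Gamma(G)$ of length at most $4mn$ that joins $A$ to $B$ and visits each given vertex with probability at most
$$4m\left(\frac{n+1}N\right)^{1/2m}.$$
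\end{theorem}

\begin{proof}
Put
$$M=2m,\qquad \e=\frac{n+1}N,\qquad\theta=\e^{1/M}.$$
We need a path of length at most $2Mn$ that visits each vertex with probability at most $2M\theta$. If $\theta>1/2$, any geodesic from $A$ to $B$ will do. So we assume that $\theta\le1/2$.

\smallskip
\emph{Step 1. A random loop.} Substitute $x=x_1x_2$ and $y=x_3x_4$ into the law. We obtain an identity
$$x_{j(1)}^{e_1}x_{j(2)}^{e_2}\cdots x_{j(M)}^{e_M}=1,\qquad e_i=\pm1,$$
which holds in $H$. From now on the index $i$ is taken modulo $M$. Since the original word is cyclically reduced, $j(i)\ne j(i+1)$ for every $i$.

For each pair $(a,b)\in A\times B$, fix a shortest word $W(a,b)$ representing $a^{-1}b$. Choose $a_1,\dots,a_4\in A$ and $b_1,\dots,b_4\in B$ uniformly and independently. Define
$$W_i=W(a_{j(i)},b_{j(i)})^{e_i},\qquad
(s_i,t_i)=\begin{cases}(a_{j(i)},b_{j(i)})&\text{if }e_i=1,\\ (b_{j(i)},a_{j(i)})&\text{if }e_i=-1.\end{cases}$$
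These objects have the following properties.
\begin{enumerate}
\item[(P1)] $|W_i|\le n$ and $s_iW_i=t_i$. One of $s_i,t_i$ is uniform on $A$, and the other is uniform on $B$.
\item[(P2)] The triples $(s_i,t_i,W_i)$ and $(s_{i+1},t_{i+1},W_{i+1})$ are independent.
\item[(P3)] $W_1W_2\cdots W_M=1$ in $G$.
\end{enumerate}
The last one holds because each $a_j^{-1}b_j$ belongs to $H$.

We shall use the following estimate twice.
\begin{enumerate}
\item[$(*)$] Let $g$ be uniform on $A$ or on $B$, and let $R$ be a random word of length at most $\ell$, independent of $g$. Then the path labeled by $R$ and starting at $g$ visits a given vertex $v$ with probability at most $(\ell+1)/N$.
\end{enumerate}
Indeed, once $R$ is fixed, each of its prefixes $R'$ gives at most one value of $g$ with $gR'=v$.

\smallskip
\emph{Step 2. The choice of a length.} For $1\le k\le M-1$, let $p_{i,k}$ be the random path that starts at $t_i$ and is labeled by $W_{i+1}\cdots W_{i+k}$. Set
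$$q_k=\max\Big\{\e,\ \max_{i,\;z\in G}\Prob(z\in p_{i,k})\Big\}\quad(1\le k\le M-1),\qquad q_M=1.$$
By (P2) and $(*)$, we have $q_1=\e$. So the product of the $M-1$ ratios $q_{k-1}/q_k$, $2\le k\le M$, equals $\e$. Hence for some $k\in\{2,\dots,M\}$,
\begin{equation}\label{jump}
\frac{q_{k-1}}{q_k}\le\e^{1/(M-1)}\le\theta .
\end{equation}

If $k=M$, the path $p_{1,M-1}$ is as required. By (P3) it goes from $t_1$ to $t_1W_1^{-1}=s_1$, its length is at most $Mn$, and it visits each vertex with probability at most $q_{M-1}\le\theta$.

\smallskip
\emph{Step 3. The shortcut.} Now let $k<M$. By (\ref{jump}), $q_k\ge2q_{k-1}\ge2\e$. Thus there are an index $i$ and a vertex $z$ with $\Prob(z\in p_{i,k})=q_k$. Let $E$ be the event that $z$ lies on $p_{i,k}$ but not on $p_{i,1}$. Then
\begin{equation}\label{PE}
\Prob(E)\ge q_k-\e\ge q_k/2.
\end{equation}

If $\dist(t_i,z)\le kn$, let $R$ be a shortest word representing $t_i^{-1}z$, chosen as a function of $t_i$ alone. Otherwise let $R$ be empty. The first case always occurs on $E$. Moreover, on $E$ there is a prefix $Q$ of $W_{i+2}\cdots W_{i+k}$ such that $z=t_iW_{i+1}Q$; we take the shortest one. Then $R=W_{i+1}Q$ in $G$, and therefore
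$$s_{i+1}R=s_{i+1}W_{i+1}Q=t_{i+1}Q.$$

On $E$, let $p$ be the path that starts at $s_{i+1}$ and is labeled by $RQ^{-1}$. It ends at $t_{i+1}$, so it joins $A$ to $B$. Its length is at most $kn+(k-1)n\le2Mn$. It consists of the path $p'$ starting at $s_{i+1}$ and labeled by $R$, followed by an initial segment of $p_{i+1,k-1}$ traversed backwards.

Fix a vertex $v$. The word $R$ depends only on $t_i$, so by (P2) it is independent of $s_{i+1}$. Before conditioning on $E$, we thus have
$$\Prob(v\in p')\le\frac{kn+1}N\le(M-1)\e\le(M-1)q_{k-1}$$
by $(*)$. Also $\Prob(v\in p_{i+1,k-1})\le q_{k-1}$ by definition. Together with (\ref{jump}) and (\ref{PE}), this gives
$$\Prob(v\in p\mid E)\le\frac{Mq_{k-1}}{q_k/2}\le2M\theta .$$
So $p$, conditioned on $E$, is the required random path.
\end{proof}

\begin{cor}\label{cut}
Under the assumptions of Theorem \ref{flow}, let $Z\subseteq G$ meet every path of length at most $4mn$ from $A$ to $B$. Then
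$$|Z|\ge\frac1{4m}\left(\frac N{n+1}\right)^{1/2m}.$$
\end{cor}

\begin{proof}
The random path always meets $Z$, so the probabilities of visiting the points of $Z$ add up to at least $1$.
\end{proof}

\begin{remark}
Apply the corollary to the union of a maximal family of disjoint paths of length at most $4mn$ from $A$ to $B$. It follows that the family has at least $(N/(n+1))^{1/2m}/(4m(4mn+1))$ members. When $N$ is exponential in $n$, so is the number of disjoint paths.
\end{remark}

\subsection{A characterization of groups with a law}

\begin{proposition}\label{converse}
A group $K$ satisfies a non-trivial law if and only if there is an integer $m\ge1$ such that, for all $x,y\in K$, the conclusion of Corollary \ref{cut} holds for all finite subsets $A,B$ of $\langle x,y\rangle$, in the Cayley graph with respect to $\{x,y\}$.
\end{proposition}

\begin{proof}
One direction is Corollary \ref{cut}. For the other, suppose that $K$ satisfies no law, and fix $m$ and $r$. Finitely many non-trivial normal subgroups of $F_2$ have non-trivial intersection. So there is a word $w\ne1$ that lies in the normal closure of each non-empty reduced word of length at most $20mr$. Choose $x,y\in K$ with $w(x,y)\ne1$. Then none of those words vanishes on $x,y$. Hence the ball of radius $(8m+1)r$ in the Cayley graph of $\langle x,y\rangle$ spans a tree.

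Let $A$ and $B$ consist of the values of the reduced words of length $r$ that begin with $x$ and with $y$, respectively. Here $N=3^{r-1}$ and $n=2r$. Every path of length at most $4mn$ from $A$ to $B$ stays in that tree, and so it passes through $1$. For large $r$, the set $Z=\{1\}$ violates the inequality.
\end{proof}

\section{Maps to hyperbolic and lacunary hyperbolic groups}\label{maps}

\subsection{An estimate at one scale}

The estimate below depends on $\delta$ only through the quantity $\delta\log(2+n/\delta)$. This is $o(n)$ as soon as $\delta=o(n)$, however slowly $n/\delta$ tends to infinity.

\begin{proposition}\label{scale}
For all positive integers $m$, $\kappa$ and $D\ge2$ there is a constant $C$ with the following property. Let $G$ be a finitely generated group and $H\le G$ a subgroup satisfying a law of length $m$. Let $n,F\ge1$, and let $Y$ be a $\delta$-hyperbolic graph with degrees at most $D$. Suppose that a map
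$$\varphi\colon\Ball_G((8m+1)n)\to Y$$
sends adjacent vertices to vertices at distance at most $\kappa$, and that its fibers have at most $F$ elements. Then
$$\log f_{H,G}(n)\le C\big(\log F+\delta\log(2+n/\delta)\big).$$
\end{proposition}

\begin{proof}
Let $U=H\cap\Ball_G(n)$ and $V=D^{2\delta+2}$. If $|U|<4VF$, the inequality is clear. Otherwise Lemma \ref{bottleneck} provides a vertex $p$ of $Y$ and sets $A,B\subseteq U$, each with at least $N=|U|/(4V)$ elements. Distances between points of $U$ are at most $2n$.

Let $k\ge0$ be the least integer with $8mn\le2^k\delta$. Put
$$\rho=(k+\kappa+1)\delta,\qquad Z=\varphi^{-1}(\Ball(p,\rho)).$$
Consider a path $g_0,\dots,g_\ell$ from $A$ to $B$ with $\ell\le8mn$. It stays in the domain of $\varphi$. A geodesic from $\varphi(g_0)$ to $\varphi(g_\ell)$ has a point within distance $\delta$ of $p$. By Lemma \ref{near}, this point is within distance $(k+\kappa)\delta$ of some $\varphi(g_j)$. Thus the path meets $Z$.

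We have $|Z|\le FD^{\rho+1}$. Corollary \ref{cut}, with $2n$ in place of $n$, now yields
$$|U|=4VN\le4D^{2\delta+2}\,(2n+1)\,\big(4mFD^{\rho+1}\big)^{2m}.$$
It remains to take logarithms. Each of the numbers $1$, $\delta$, $\rho$ and
$$\log(2n+1)\le\log\delta+\log(1+2n/\delta)$$
is at most $\delta\log(2+n/\delta)$ times a constant depending only on $m$ and $\kappa$.
\end{proof}

\subsection{Regular maps and subgroups}

\begin{theorem}\label{lacunary}
Let $L$ be a lacunary hyperbolic group and $P$ a finitely generated group of subexponential growth. Suppose that a finitely generated group $G$ admits a regular map to $L\times P$. Then every subgroup $H\le G$ satisfying a non-trivial law has
$$\liminf_{n\to\infty}\frac{\log f_{H,G}(n)}n=0.$$
In particular, if $G$ satisfies a non-trivial law, then it has subexponential growth.
\end{theorem}

\begin{proof}
Let $m$ be the length of a law of $H$, and let $L_i,\delta_i,r_i$ be given by Theorem \ref{limit}. Let $\psi=(\psi_L,\psi_P)$ be a $\kappa$-regular map from $G$ to $L\times P$. Composing with a translation, we may assume that $\psi(1)=(1,1)$. For large $i$, put
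$$n_i=\left\lfloor\frac{r_i-\kappa}{(8m+1)\kappa}\right\rfloor,\qquad\Omega_i=\Ball_G((8m+1)n_i).$$
Then $n_i\to\infty$, $\delta_i/n_i\to0$, and $\psi_L(\Omega_i)\subseteq\Ball_L(r_i-\kappa)$.

The epimorphism $L_i\to L$ restricts to a bijection from $\Ball_{L_i}(r_i)$ to $\Ball_L(r_i)$, and this bijection preserves word length. Let $\varphi_i\colon\Omega_i\to L_i$ be the composition of $\psi_L$ with its inverse.

Suppose that $g,g'\in\Omega_i$ are adjacent. Then $\psi_L(g')=\psi_L(g)u$ for a word $u$ of length at most $\kappa$. The elements $\varphi_i(g')$ and $\varphi_i(g)u$ lie in $\Ball_{L_i}(r_i)$ and have the same image in $L$, so they are equal. Thus $\dist(\varphi_i(g),\varphi_i(g'))\le\kappa$.

Since $\psi_P(\Omega_i)\subseteq\Ball_P((8m+1)\kappa n_i)$, the fibers of $\varphi_i$ have at most
$$F_i=\kappa\,\gamma_P((8m+1)\kappa n_i)$$
elements, and $\log F_i=o(n_i)$. The degrees of the graphs $\Gamma(L_i)$ are bounded independently of $i$. Hence Proposition \ref{scale} applies with one constant $C$ for all large $i$, and
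$$\frac{\log f_{H,G}(n_i)}{n_i}\le C\left(\frac{\log F_i}{n_i}+\frac{\delta_i}{n_i}\log\Big(2+\frac{n_i}{\delta_i}\Big)\right)\longrightarrow0 .$$
For the last assertion take $H=G$ and recall that $\frac1n\log\gamma_G(n)$ converges.
\end{proof}

\begin{cor}\label{subgroups}
Let $H$ be a subgroup of a lacunary hyperbolic group $L$.
\begin{enumerate}
\item[(a)] If $H$ has exponential growth in $L$, then it satisfies no non-trivial law.
\item[(b)] If $H$ is finitely generated and quasi-isometric to a finitely generated group satisfying a non-trivial law, then $H$ is virtually cyclic or has intermediate growth.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Apply Theorem \ref{lacunary} to the identity map of $G=L$, with $P$ trivial.

(b) Let $G$ be a group with a law that is quasi-isometric to $H$. The composition $G\to H\to L$ is regular. By Theorem \ref{lacunary}, $G$ has subexponential growth, and hence so does $H$.

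Suppose that the growth of $H$ is polynomial. Then $H$ is virtually nilpotent \cite{Gr}, and in particular finitely presented. A finitely presented subgroup of a lacunary hyperbolic group embeds in a hyperbolic group \cite[Theorem 3.18(a)]{OOS}. Virtually nilpotent subgroups of hyperbolic groups are virtually cyclic.
\end{proof}

If the hyperbolicity constant is fixed, the same estimate gives a stronger conclusion.

\begin{theorem}\label{hypnil}
Let $G$ be a finitely generated group satisfying a non-trivial law. Suppose that $G$ admits a regular map to $Y\times\Gamma(P)$, where $Y$ is a hyperbolic graph of bounded degree and $P$ is a finitely generated group. Then there is a constant $C$ such that
$$\gamma_G(n)\le\big(n\,\gamma_P(Cn)\big)^C\qquad\text{for all }n\ge2.$$
In particular, if $P$ is virtually nilpotent, then so is $G$.
\end{theorem}

\begin{proof}
Let the map be $\kappa$-regular, and let $m$ be the length of a law of $G$. On $\Ball_G((8m+1)n)$, the $Y$-coordinate of the map has fibers with at most $\kappa\gamma_P((8m+1)\kappa n)$ elements. Apply Proposition \ref{scale} with $H=G$ and with $\delta$ independent of $n$. The last assertion follows from Gromov's theorem.
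\end{proof}

\section{Cut sets}\label{cuts}

In this section $G$ is a finitely generated group satisfying a law of length $m$, and $\gamma=\gamma_G$.

\subsection{Asymptotic cones}

\begin{theorem}\label{cones}
Suppose that $G$ has exponential growth. Let $\mathcal C=\Con^\omega(G,d)$ be any asymptotic cone, and let $K\subset\mathcal C$ be closed and separable. Then $\mathcal C\setminus K$ is path connected.
\end{theorem}

\begin{proof}
We may assume that $K$ is not empty. Choose $h>0$ with $\gamma(r)\ge e^{hr}$ for all integers $r\ge0$, and let $D\ge2$ bound the degrees of $\Gamma(G)$. Let $x,y\in\mathcal C\setminus K$ be represented by $(x_j)$ and $(y_j)$. Choose $\eta>0$ smaller than the distances from $x$ and from $y$ to $K$. Put
$$A_j=\Ball(x_j,\eta d_j),\quad B_j=\Ball(y_j,\eta d_j),\quad n_j=\lceil(\dist(x,y)+3\eta)d_j\rceil .$$
Both balls have at least $e^{h(\eta d_j-1)}$ elements. For $\omega$-almost all $j$, the distances between their points are at most $n_j$. By Corollary \ref{cut}, for $\omega$-almost all $j$, a set meeting all paths of length at most $4mn_j$ from $A_j$ to $B_j$ has at least $\exp(h\eta d_j/(3m))$ elements.

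Let $z^1,z^2,\dots$ be a dense sequence in $K$, with $z^t$ represented by $(z^t_j)$. Set
$$\e=\frac{h\eta}{4m\log D},\qquad Z_j=\bigcup_{t\le d_j}\Ball(z^t_j,\e d_j).$$
Then $|Z_j|\le d_jD\exp(h\eta d_j/(4m))$, which is less than $\exp(h\eta d_j/(3m))$ for large $j$. So for $\omega$-almost all $j$ there is a path of length at most $4mn_j$ from $A_j$ to $B_j$ that misses $Z_j$.

The limit of these paths stays at distance at least $\e$ from every $z^t$, and hence from $K$. Its endpoints are within distance $\eta$ of $x$ and $y$, respectively. Geodesics joining them to $x$ and $y$ miss $K$ by the choice of $\eta$.
\end{proof}

\subsection{Coarse separation}

\begin{theorem}\label{coarse}
Let $Z\subset G$ and let $r$ be a positive integer. Suppose that two distinct components of $\Gamma(G)\setminus Z$ each contain a ball of radius $r$. Then for some $x\in G$,
$$|Z\cap\Ball(x,(12m+1)r)|\ \ge\ \frac1{4m}\left(\frac{\gamma(r)}{4r+4}\right)^{1/2m}.$$
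\end{theorem}

\begin{proof}
Let $X$ be the vertex set of one of the two components. The function $x\mapsto|X\cap\Ball(x,r)|$ takes both values $\gamma(r)$ and $0$. Since $\Gamma(G)$ is connected, there are adjacent vertices $x,x'$ such that it is at least $\gamma(r)/2$ at $x$ and less than $\gamma(r)/2$ at $x'$. Put
$$A=\Ball(x,r)\cap X,\qquad B=\Ball(x',r)\setminus X.$$
Both sets have at least $\gamma(r)/2$ elements, and distances between their points are at most $n=2r+1$. Every path from $A$ to $B$ leaves $X$, and therefore meets $Z$. If its length is at most $4mn\le12mr$, it stays in $\Ball(x,(12m+1)r)$. Now apply Corollary \ref{cut}.
\end{proof}

\begin{cor}
Suppose that $G$ has exponential growth. Let $K\le G$, and suppose that the complement of some bounded neighborhood of $K$ has two components that contain arbitrarily large balls. Then $K$ has exponential growth in $G$.
\end{cor}

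\begin{proof}
The $R$-neighborhood of $K$ meets any ball of radius $t$ in at most $\gamma(R)f_{K,G}(2t+2R)$ points. Apply Theorem \ref{coarse} for every $r$.
\end{proof}

\subsection{The separation profile}

By definition \cite{BST}, $\sep_G(n)$ is the least $s$ with the following property: every subgraph of $\Gamma(G)$ with $k\le n$ vertices can be split into components with at most $k/2$ vertices by deleting at most $s$ vertices.

\begin{theorem}\label{separation}
If $G$ is not virtually nilpotent, then $\sep_G(n)\ge n^{1/(54m^2)}$ for all sufficiently large $n$.
\end{theorem}

\begin{proof}
Let $U=\Ball_G(r)$, and let $\Omega$ be the subgraph spanned by $\Ball_G((8m+1)r)$. It has $|\Omega|\le\gamma(r)^{8m+1}$ vertices. Put $s=\sep_G(|\Omega|)$.

We delete vertices from $\Omega$ in steps. As long as some component contains more than half of $U$, we delete at most $s$ of its vertices so as to split it into pieces of at most half its size. There is never more than one such component, so the process stops after at most $1+\log_2|\Omega|$ steps. The deleted set $Z$ satisfies
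$$|Z|\le s\,\big(1+(8m+1)\log_2\gamma(r)\big),$$
and no component of $\Omega\setminus Z$ contains more than half of $U$.

Suppose first that $|Z|<|U|/2$. Then some union of components of $\Omega\setminus Z$ meets $U$ in a set $A$ with $|U|/4\le|A|\le|U|/2$. Indeed, either one component does so, or each component contains less than a quarter of $U$ and we can add them one at a time. Let $B=U\setminus A$. A path of length at most $8mr$ from $A$ to $B$ stays in $\Omega$, and so it meets $Z$. By Corollary \ref{cut},
$$|Z|\ge\frac1{4m}\left(\frac{\gamma(r)}{4(2r+1)}\right)^{1/2m}.$$
This inequality is obvious in the remaining case $|Z|\ge|U|/2$. Comparing the two bounds for $|Z|$ and using (\ref{superpoly}), we get $s\ge\gamma(r)^{1/3m}$ for all large $r$.

Given a large $n$, take the largest $r$ with $\gamma(r)^{8m+1}\le n$. Then $|\Omega|\le n$. Since $\gamma(r+1)\le\gamma(r)^2$, we also have $n<\gamma(r)^{18m}$. Hence
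$$\sep_G(n)\ge s\ge\gamma(r)^{1/3m}\ge n^{1/(54m^2)}.\qedhere$$
\end{proof}

\section{Open problems}\label{open}

\subsection{Intermediate growth}

Corollary \ref{subgroups} leaves one case open.

\begin{prob}
Is every finitely generated subgroup of a lacunary hyperbolic group that satisfies a non-trivial law virtually cyclic?
\end{prob}

A counterexample would be a group of intermediate growth satisfying a law. In the other direction, one can ask whether the growth condition in Theorem \ref{I2}(a) is the only obstruction.

\begin{prob}
Does every finitely generated group of subexponential growth coarsely embed in a lacunary hyperbolic group?
\end{prob}

\subsection{The dependence on the law}

The exponent in Theorem \ref{separation} tends to zero as the law gets longer. We do not know whether this is necessary.

\begin{prob}
Is it true that for every $\e>0$ there is a finitely generated group of exponential growth that satisfies a non-trivial law and has separation profile $O(n^\e)$? Do free Burnside groups of large odd exponent give examples?
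\end{prob}

\end{document}
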